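\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\h}{\hookrightarrow_h}
\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Hl}{\{H_\lambda\}_{\lambda\in\Lambda}}
\newcommand{\Kj}{\{K_j\}_{j\in J}}
\newcommand{\hd}{\widehat{d}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Isomorphism of simple Kazhdan groups is universal]{The isomorphism relation for simple Kazhdan groups is universal}
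\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that isomorphism of finitely generated simple groups with Kazhdan's property (T) is a universal countable Borel equivalence relation, and that the same is true of bi-embeddability. This settles the universality problems of Thomas and Williams for simple groups and for Kazhdan groups. More generally, isomorphism is universal on the common simple quotients of any countable family of countable acylindrically hyperbolic groups. The proof makes the common quotient construction of Minasyan and Osin equivariant and then iterates it.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ and $E'$ be Borel equivalence relations on standard Borel spaces $Z$ and $Z'$. A Borel map $f\colon Z\to Z'$ is a \emph{reduction} of $E$ to $E'$ if
$$
z\,E\,z' \iff f(z)\,E'\,f(z')
$$
for all $z,z'\in Z$. A Borel equivalence relation is \emph{countable} if its classes are countable. A countable Borel equivalence relation is \emph{universal} if every other one reduces to it.

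Let $\cG_d$ be the space of marked $d$-generated groups, that is, the set of normal subgroups of the free group $F_d$ with the topology inherited from $2^{F_d}$. Isomorphism and bi-embeddability are countable Borel equivalence relations on $\cG=\bigsqcup_d\cG_d$. Thomas and Velickovic \cite{TV} proved that the first is universal, and Williams \cite{Wil} proved the same for the second.

The groups used in those proofs are neither simple nor Kazhdan. Whether universality persists in these two classes is a problem raised by Thomas and by Thomas and Williams \cite{Tho,TW}. To our knowledge, the best earlier results are as follows. On finitely generated simple groups, both relations are non-smooth: they do not reduce to equality of real numbers \cite{Tho,TW}. On Kazhdan groups, both are weakly universal: they receive a countable-to-one Borel homomorphism from every countable Borel equivalence relation \cite{TW}. Such a homomorphism may merge classes, so it need not be a reduction.

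We solve both problems at once, as a consequence of a theorem about quotients. Recall that a group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space \cite{Osi16}. Minasyan and Osin \cite{MO} showed that countably many countable groups in this class always have a common finitely generated acylindrically hyperbolic quotient. Our main result says that common quotients are as hard to classify as arbitrary finitely generated groups, even if only the simple ones are considered.

\begin{thm}\label{main}
Let $Q_k$, $k\in\N$, be countable acylindrically hyperbolic groups, and let $E$ be a countable Borel equivalence relation on a standard Borel space $Z$. Then there is a Borel map $Z\to\cG_2$, $z\mapsto G_z$, with the following properties.
\begin{enumerate}
\item[(a)] Each $G_z$ is infinite and simple, and is a quotient of every $Q_k$.
\item[(b)] $G_z\cong G_{z'}$ if and only if $z\,E\,z'$.
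\item[(c)] If there is a prime $p$ such that no $Q_k$ has an element of order $p$, then $G_z$ embeds in $G_{z'}$ only if $z\,E\,z'$.
\end{enumerate}
The same holds with ``infinite and simple'' replaced by ``acylindrically hyperbolic''.
\end{thm}

Applying the theorem to a single torsion-free hyperbolic group with property (T) gives the following.

\begin{cor}\label{cor1}
Isomorphism and bi-embeddability are universal countable Borel equivalence relations on the space of finitely generated simple Kazhdan groups. In particular, they are universal on the space of finitely generated simple groups and on the space of Kazhdan groups.
\end{cor}

Any property that passes to infinite quotients can be added in the same way, provided some countable acylindrically hyperbolic group has it. For example, a group has \emph{property $FL^p$} if all its affine isometric actions on $L^p$-spaces have fixed points. A finitely generated group has \emph{non-uniform exponential growth} if it has exponential growth, but the infimum of its growth rates over all finite generating sets is $1$. Acylindrically hyperbolic groups with these properties were constructed in \cite{MO} and, recently, by Sauer and Schesler \cite{SS}.

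\begin{cor}\label{cor2}
Every countable Borel equivalence relation reduces to isomorphism of $2$-generated simple groups $G$ satisfying all of the following:
\begin{enumerate}
\item[(a)] $G$ is a quotient of every non-elementary hyperbolic group;
\item[(b)] $G$ has property $FL^p$ for all $p\in[1,+\infty)$;
\item[(c)] $G$ has non-uniform exponential growth.
\end{enumerate}
\end{cor}

Simple quotients of hyperbolic-like groups are traditionally obtained by adding relations one at a time, following Gromov \cite{Gro} and Olshanskii \cite{Ols}; see also \cite{Osi10,Hull}. The outcome depends on the order in which the relations are added, so isomorphic inputs have no reason to give isomorphic outputs. We get around this with the main idea of \cite{MO}. One cones off infinite cyclic subgroups in infinitely many groups, keeping the hyperbolicity constants uniformly bounded. In the free product of these groups, infinitely many relations of bounded length can then be imposed \emph{simultaneously}.

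In \cite{MO} this is done once, in order to preserve acylindrical hyperbolicity. Here we use it to preserve symmetry: each step adds whole orbits of relations under a free group of automorphisms. The resulting groups are told apart by their conjugacy classes of elements of finite order. Encoding combinatorial data in the torsion of small cancellation groups is a familiar device, used for instance in \cite{Wil}. Small cancellation was used to make a prescribed group act on a Kazhdan group by Ollivier and Wise \cite{OW}.

Section 2 recalls the facts we need about hyperbolically embedded subgroups. In Section 3 we extend \cite[Proposition 3.3]{MO} to relators that can force simplicity, and show that the quotient map does not change the conjugacy classes of torsion elements. The equivariant iteration is carried out in Section 4. Theorem \ref{main} and its corollaries are proved in Section 5.

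\section{Preliminaries}

We call a metric space \emph{$\delta$-hyperbolic} if all points $x,y,z,w$ satisfy
$$
d(x,z)+d(y,w)\le\max\{d(x,y)+d(z,w),\ d(x,w)+d(y,z)\}+\delta .
$$
All generating sets are assumed to be symmetric.

Let $\Hl$ be a family of subgroups of a group $G$, and let $X\subseteq G$ generate $G$ together with these subgroups. Put $\cH=\bigsqcup_\lambda H_\lambda$, and let $\Gamma(G,X\sqcup\cH)$ be the Cayley graph with respect to the alphabet $X\sqcup\cH$. The edges labelled by letters of $H_\lambda$ form a complete subgraph on each left coset of $H_\lambda$; we call these the \emph{coset subgraphs}. For $h,h'\in H_\lambda$, let $\hd_\lambda(h,h')$ be the least length of a path from $h$ to $h'$ that uses no edge of the coset subgraph on $H_\lambda$. This is a left invariant metric on $H_\lambda$ with values in $[0,+\infty]$.

\begin{defn}[\cite{DGO}]
The family $\Hl$ is \emph{hyperbolically embedded} in $G$ with respect to $X$, written $\Hl\h(G,X)$, if $\Gamma(G,X\sqcup\cH)$ is hyperbolic and every ball of finite radius in every $(H_\lambda,\hd_\lambda)$ is finite.
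\end{defn}

The index set $\Lambda$ is allowed to be infinite.

\begin{lem}\label{basic}
Suppose that $\Hl\h(G,X)$.
\begin{enumerate}
\item[(a)] If $\lambda\ne\lambda'$, then $H_\lambda\cap H_{\lambda'}$ is finite \cite[Proposition 4.33]{DGO}.
\item[(b)] If some $H_\lambda$ is infinite and proper, then $G$ is acylindrically hyperbolic \cite[Remark 4.26]{DGO}, \cite[Theorem 1.2]{Osi16}.
\item[(c)] If $X\subseteq X'\subseteq\langle X\rangle$ and the elements of $X'$ have bounded $X$-length, then $\Hl\h(G,X')$ \cite[Lemma 4.4]{MO}.
\end{enumerate}
\end{lem}

An acylindrically hyperbolic group has a largest finite normal subgroup, its \emph{finite radical}. The quotient by it is acylindrically hyperbolic and has trivial finite radical; see \cite[Section 5]{MO}. The next two lemmas provide the uniformity on which everything else rests.

\begin{lem}[{\cite[Lemma 4.6]{MO}}]\label{uniform}
There is an absolute constant $D$ such that every acylindrically hyperbolic group $Q$ with trivial finite radical has a generating set $X$ and elements $a,b$ of infinite order for which $\{\langle a\rangle,\langle b\rangle\}\h(Q,X)$ and $\Gamma(Q,X\sqcup\langle a\rangle\sqcup\langle b\rangle)$ is $D$-hyperbolic.
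\end{lem}

\begin{lem}[{\cite[Lemma 4.7]{MO}}]\label{free}
Let each of the groups $G_i$, $i\in I$, have a family of subgroups that is hyperbolically embedded with respect to a subset $X_i$. If the corresponding Cayley graphs have a common hyperbolicity constant, then the union of these families is hyperbolically embedded in $\ast_{i\in I}G_i$ with respect to $\bigcup_i X_i$.
\end{lem}

A path is \emph{$(\frac14,1)$-quasi-geodesic} if the endpoints of each subpath of length $l$ are at distance at least $l/4-1$. Two paths are \emph{$\e$-close} if their initial vertices are at distance at most $\e$, and so are their terminal vertices. We say that a word in $X\sqcup\cH$ is \emph{$C$-reduced} if
\begin{enumerate}
\item[(W1)] no two consecutive letters belong to $X$;
\item[(W2)] each letter $h\in H_\lambda$ of the word satisfies $\hd_\lambda(1,h)>C$;
\item[(W3)] no two consecutive letters belong to the same $H_\lambda$, and in each subword $hxh'$ with $h,h'\in H_\lambda$ and $x\in X$, the element $x$ is not in $H_\lambda$.
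\end{enumerate}

\begin{lem}[{\cite[Lemma 4.21]{DGO}}]\label{consec}
Suppose that $\Hl\h(G,X)$. There is a constant $C$ such that the following hold in $\Gamma(G,X\sqcup\cH)$.
\begin{enumerate}
\item[(a)] Paths with $C$-reduced labels are $(\frac14,1)$-quasi-geodesic.
\item[(b)] For all $\e>0$ and $r\in\N$ there is $L$ with the following property. If $p,q$ are $\e$-close paths with $C$-reduced labels and $p$ has length at least $L$, then there are consecutive $\cH$-edges $e_1,\dots,e_r$ of $p$ and consecutive $\cH$-edges $f_1,\dots,f_r$ of $q$ such that $e_i$ and $f_i$ lie in the same coset subgraph for each $i$.
\end{enumerate}
\end{lem}

Here consecutive $\cH$-edges are either adjacent or separated by one $X$-edge. We also record two standard facts about isometries.

\begin{lem}\label{isom}
Let $\Omega$ be a $\delta$-hyperbolic length space, where $\delta>0$.
\begin{enumerate}
\item[(a)] Every finite group of isometries of $\Omega$ has an orbit of diameter at most $6\delta$.
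\item[(b)] If an isometry $g$ moves each of $x,y\in\Omega$ by at most $\e$, then $x$ and $y$ are joined by a path whose points are all moved by at most $\e+2\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $O$ be an orbit, $r(z)=\max_{o\in O}d(z,o)$ and $r_0=\inf r$. Take $c$ with $r(c)\le r_0+\delta$. Given $g$ in the group, choose $m$ within $d(c,gc)/2+\delta$ of both $c$ and $gc$, and $o\in O$ with $d(m,o)\ge r_0$. The four-point inequality gives $r_0+d(c,gc)\le d(c,gc)/2+r_0+3\delta$.

(b) Let $m$ lie on a path from $x$ to $y$ of length at most $d(x,y)+\delta$. Since $d(gm,x)\le d(m,x)+\e$ and $d(gm,y)\le d(m,y)+\e$, the four-point inequality gives $d(m,gm)+d(x,y)\le d(x,y)+\e+2\delta$.
\end{proof}

\section{Small cancellation quotients that preserve torsion}

Throughout this section we fix
$$
\Hl\cup\Kj\h(G,X),
$$
where all $H_\lambda$ are infinite cyclic. We put $\cK=\bigsqcup_j K_j$, $\Gamma=\Gamma(G,X\sqcup\cH\sqcup\cK)$ and $Y=X\cup\bigcup_\lambda H_\lambda$. The metrics $\hd_\lambda$ are computed in $\Gamma$. The subgroups $H_\lambda$ will supply the letters of the relators, while the subgroups $K_j$ are saved for later use.

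\begin{defn}
An epimorphism is \emph{torsion-faithful} if it induces a bijection between the sets of conjugacy classes of elements of finite order.
\end{defn}

Such a map preserves the orders of torsion elements. Compositions of torsion-faithful epimorphisms are torsion-faithful. So is the map from the first term of a sequence of torsion-faithful epimorphisms to the direct limit, because each relation $g^k=1$ or $ugu^{-1}=g'$ in the limit already holds at a finite stage.

\begin{defn}\label{sparse}
A set $\cW$ of words in $X\sqcup\cH$ is \emph{$n$-sparse} if
\begin{enumerate}
\item[(S1)] the lengths of its words are bounded above and are at least $n$;
\item[(S2)] all powers of its words are $n$-reduced;
\item[(S3)] among any seven consecutive $\cH$-letters of a power of a word from $\cW$, some two are adjacent;
\item[(S4)] if $h,h'\in H_\lambda$ are letters at two different places in the words of $\cW^{\pm1}$ (in one word or in two), then $\hd_\lambda(h,h')>n$.
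\end{enumerate}
\end{defn}

\begin{prop}\label{SCQ}
There is $n_0$ such that the following holds for all $n\ge n_0$. Let $\cW$ be $n$-sparse, and let $\pi\colon G\to\overline G$ be the quotient by the normal closure of $\cW$. Then
\begin{enumerate}
\item[(a)] $\pi$ is injective on each $K_j$, and $\{\pi(K_j)\}_{j\in J}\h(\overline G,\pi(Y))$;
\item[(b)] $\pi$ is torsion-faithful.
\end{enumerate}
\end{prop}

For relators containing a single letter from $X$, part (a) is essentially \cite[Proposition 3.3]{MO}. We will deduce both parts from one lemma, whose proof adapts the arguments of \cite{Osi10} and \cite[Section 5]{Hull}.

From now on $n\ge\max\{C,6\}$, where $C$ is given by Lemma \ref{consec}, and $\cW$ is $n$-sparse. A \emph{track} is an oriented bi-infinite path in $\Gamma$ labelled by $\cdots WWW\cdots$ for some $W\in\cW^{\pm1}$. Tracks are $(\frac14,1)$-quasi-geodesic by (S2). By (S4), the label of an $\cH$-edge of a track determines both $W$ and the place in $W$. If a copy of $W$ on a track $\ell$ starts at the vertex $g$, we call $w_\ell=gWg^{-1}$ the \emph{period} of $\ell$. It does not depend on the copy, and it generates the stabilizer of $\ell$ in $G$. No element of $G$ reverses a track, since $W$ and $W^{-1}$ have no $\cH$-letter in common.

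\begin{lem}\label{tracks}
For every $\e>0$ there is $L=L(\e)$, independent of $n$ and $\cW$, such that two tracks coincide whenever they contain $\e$-close subpaths one of which has length at least $L$.
\end{lem}

\begin{proof}
Let $p,q$ be the subpaths, and apply Lemma \ref{consec}(b) with $r=9$. Let $\Sigma_i$ be the coset subgraph containing $e_i$ and $f_i$, and let $H_{\lambda_i}$ be the corresponding subgroup. By (W3), $\Sigma_i\ne\Sigma_{i+1}$.

Fix $2\le i\le 8$. To go from the end of $e_i$ to the end of $f_i$, follow $p$ to the start of $e_{i+1}$, cross $\Sigma_{i+1}$ to the start of $f_{i+1}$, and go back along $q$. This uses at most three edges, none of them in $\Sigma_i$. The starts of $e_i$ and $f_i$ are joined in the same way through $\Sigma_{i-1}$. As $H_{\lambda_i}$ is abelian, the labels of $e_i$ and $f_i$ are at $\hd_{\lambda_i}$-distance at most $6$. By (S4), they are the same letter at the same place of the same word.

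By (S3), there is $2\le i\le7$ such that $e_i$ and $e_{i+1}$ are adjacent. Then $f_i$ and $f_{i+1}$ are adjacent too, and $\lambda_i\ne\lambda_{i+1}$. Lemma \ref{basic}(a) gives $H_{\lambda_i}\cap H_{\lambda_{i+1}}=\{1\}$, so $\Sigma_i$ and $\Sigma_{i+1}$ have only one common vertex. Hence $e_i$ and $f_i$ have the same end and the same label, and the tracks coincide.
\end{proof}

For part (a) we use the following condition; see \cite[Definition 3.1]{MO}. Let $\mathcal R$ be a set of words closed under inversion and cyclic shifts. It satisfies $C(\e,\mu,\frac14,1,\nu)$ if its words have length at least $\nu$ and label $(\frac14,1)$-quasi-geodesic paths in $\Gamma$, and if the following holds. Whenever $U,U'$ are prefixes of $R,R'\in\mathcal R$ with $\max\{\|U\|,\|U'\|\}\ge\mu\|R\|$, and $U'=yUy'$ in $G$ for some $y,y'$ of length at most $\e$ in $\Gamma$, we have $yRy^{-1}=R'$ in $G$.

\begin{lem}[{\cite[Lemma 4.4]{Hull}, as applied in the proof of \cite[Proposition 3.3]{MO}}]\label{hull}
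There are $\e,\mu,\nu>0$ such that, if $\mathcal R$ is a set of words of bounded length in $X\sqcup\cH$ satisfying $C(\e,\mu,\frac14,1,\nu)$, then the quotient of $G$ by the normal closure of $\mathcal R$ satisfies conclusion \textup{(a)} of Proposition \ref{SCQ}.
\end{lem}

For part (b) we use geometric small cancellation theory, which is due to Delzant and Gromov \cite{DG} and was developed further by Coulon \cite{Cou14,Cou}. Let $G$ act isometrically on a $\delta$-hyperbolic geodesic space $\Omega$, where $\delta>0$. A cyclic subgroup $H$ generated by a loxodromic element has a \emph{cylinder} $Y_H\subseteq\Omega$, a small neighborhood of the union of its quasi-axes. We only need to know that $Y_H$ lies within bounded distance of any $H$-invariant quasi-geodesic line, the bound depending only on $\delta$ and the quasi-geodesic constants.

Let $\cQ$ be a conjugation-invariant family of such subgroups, and let $N$ be the subgroup they generate. Let $\Delta(\cQ)$ be the supremum, over distinct $H,H'\in\cQ$, of the diameter of the intersection of the $5\delta$-neighborhoods of $Y_H$ and $Y_{H'}$. Let $T(\cQ)$ be the infimum of the stable translation lengths of the generators of the groups in $\cQ$. For $\rho>0$, the \emph{cone-off} $\dot\Omega$ is the length space obtained by attaching a hyperbolic cone of radius $\rho$ along each $Y_H$. The group $G$ acts isometrically on $\dot\Omega$. Distinct apices are at least $2\rho$ apart, and the stabilizer of the apex over $Y_H$ is the normalizer of $H$. We write $\overline\Omega=\dot\Omega/N$, and $\bar x$ for the image of $x\in\dot\Omega$.

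\begin{thm}[{see \cite[Theorem 4.8]{Cou}}]\label{cone}
There are absolute constants $\delta_0,\delta_1,\Delta_0,\rho_0>0$ such that, if $\delta\le\delta_0$, $\Delta(\cQ)\le\Delta_0$, $\rho\ge\rho_0$ and $T(\cQ)\ge10\pi\sinh\rho$, then
\begin{enumerate}
\item[(a)] $\dot\Omega$ and $\overline\Omega$ are $\delta_1$-hyperbolic length spaces;
\item[(b)] $N$ acts freely on the complement of the set of apices;
\item[(c)] if $x\in\dot\Omega$ is at distance at least $\rho/10$ from all apices, then the projection maps the open ball $B(x,\rho/20)$ isometrically onto $B(\bar x,\rho/20)$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Proposition \ref{SCQ}]
(a) Take $\e,\mu,\nu$ from Lemma \ref{hull} and assume $n\ge\max\{\nu,L(\e)/\mu\}$. Let $\mathcal R$ consist of the cyclic shifts of the words in $\cW^{\pm1}$. Given $R,R',U,U',y,y'$ as in the definition above, consider the track that reads $R$ from the vertex $y$ and the track that reads $R'$ from the vertex $1$. Their subpaths labelled by $U$ and $U'$ are $\e$-close, so the tracks coincide by Lemma \ref{tracks}. Their periods are $yRy^{-1}$ and $R'$, which are therefore equal. Thus Lemma \ref{hull} applies.

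(b) Let $\cQ$ consist of the subgroups $\langle w_\ell\rangle$, where $\ell$ ranges over all tracks. Then $N=\ker\pi$. The cylinder of $\langle w_\ell\rangle$ lies in a neighborhood of $\ell$ whose radius depends only on the hyperbolicity constant of $\Gamma$. If two cylinders have a long overlap, then the two tracks, suitably oriented, have long subpaths that are uniformly close. Hence Lemma \ref{tracks} bounds $\Delta(\cQ)$ independently of $n$ and $\cW$. Also $T(\cQ)\ge n/4$. An element normalizing $\langle w_\ell\rangle$ moves $\ell$ to a track at finite Hausdorff distance from $\ell$, so by Lemma \ref{tracks} it stabilizes $\ell$. Thus each group in $\cQ$ is its own normalizer.

Let $\Omega$ be $\Gamma$ rescaled by a factor, independent of $n$, for which $\delta\le\delta_0$ and $\Delta(\cQ)\le\Delta_0$. Put $\rho=\max\{\rho_0,1000\delta_1\}$. Theorem \ref{cone} applies for all large $n$. The stabilizers of the apices are infinite cyclic in $G$ and trivial in $\overline G$.

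Call $x\in\dot\Omega$ \emph{regular} if it is at distance at least $\rho/10$ from all apices. Parts (b) and (c) of Theorem \ref{cone} give the following.
\begin{enumerate}
\item[($*$)] If $x$ is regular and $\bar h\in\overline G$ moves $\bar x$ by less than $\rho/20$, then $\bar h$ has exactly one preimage $h\in G$ that moves $x$ by less than $\rho/20$. Moreover, $d(x,hx)=d(\bar x,\bar h\bar x)$.
\end{enumerate}
A non-trivial element of $\overline G$ moves the image of every apex by at least $2\rho$. Therefore:
\begin{enumerate}
\item[($**$)] If a non-trivial element of $\overline G$ moves $\bar x$ by at most $8\delta_1$, then $x$ is regular.
\end{enumerate}

Let $\bar g\ne1$ have finite order. By Lemma \ref{isom}(a), the $\langle\bar g\rangle$-orbit of some point $\bar x$ has diameter at most $6\delta_1$. By ($**$) and ($*$), each element of $\langle\bar g\rangle$ has a preimage moving $x$ by at most $6\delta_1$. These preimages form a subgroup, by the uniqueness in ($*$). So $\bar g$ is the image of an element of finite order.

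Next, $N$ is torsion-free. Indeed, an element $g\in N$ of finite order moves some $x\in\dot\Omega$ by at most $6\delta_1$. If $x$ is regular, then $g=1$ by ($*$). Otherwise $g$ moves an apex by less than $2\rho$, so it lies in the stabilizer of that apex, and again $g=1$.

Finally, let $g,g'\in G$ be non-trivial elements of finite order with conjugate images. After conjugating $g'$, we may assume that they have the same image $\bar g$, and $\bar g\ne1$. Choose $x,x'\in\dot\Omega$ that are moved at most $6\delta_1$ by $g$ and $g'$, respectively. Lemma \ref{isom}(b) gives points $\bar x=\bar x_0,\bar x_1,\dots,\bar x_r=\bar x'$ such that $d(\bar x_i,\bar x_{i+1})\le\delta_1$ and $d(\bar x_i,\bar g\bar x_i)\le8\delta_1$. All their preimages are regular by ($**$). So we can choose preimages $x_0=x,x_1,\dots,x_r$ with $d(x_i,x_{i+1})\le\delta_1$.

If $d(x_i,gx_i)\le8\delta_1$, then $x_{i+1}$ and $gx_{i+1}$ lie in $B(x_i,\rho/20)$, whence
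$$
d(x_{i+1},gx_{i+1})=d(\bar x_{i+1},\bar g\bar x_{i+1})\le8\delta_1 .
$$
By induction, $g$ moves $x_r$ by at most $8\delta_1$. Write $x_r=ux'$ with $u\in N$. Then $ug'u^{-1}$ is also a preimage of $\bar g$ moving $x_r$ by at most $8\delta_1$, and ($*$) gives $g=ug'u^{-1}$.
\end{proof}

\section{Constructing equivariant families of quotients}

Let $Q_k$, $k\in\N=\{0,1,\dots\}$, be countable acylindrically hyperbolic groups with trivial finite radicals. Fix distinct primes $p_0,\dots,p_6$. Let $F$ be the free group on $s,t$, acting on the space $2^F$ of its subsets by left translations.

We first define a tree $\cT$ whose vertices are colored by these primes. Start with the Cayley tree of $F$, and give its vertices the color $p_0$. Subdivide each edge from $\gamma$ to $\gamma s$ by two vertices of colors $p_1,p_2$, in this order. Subdivide each edge from $\gamma$ to $\gamma t$ by two vertices of colors $p_3,p_4$, in this order. Attach to each $\gamma\in F$ two leaves, of colors $p_5$ and $p_6$. The group $F$ acts on $\cT$ preserving colors. For $S\subseteq F$, let $\cT_S$ be obtained from $\cT$ by deleting the leaf of color $p_6$ at each $\gamma\in S$ and the leaf of color $p_5$ at each $\gamma\notin S$.

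Let $V$ be the group generated by the vertices of $\cT$, subject to the relations that $v^p=1$ if $v$ has color $p$, and that adjacent vertices commute. Define $V_S$ in the same way from $\cT_S$. Let $B$ be the free product of all the $Q_k$ and of infinite cyclic groups $\langle c_{m,i}\rangle$, where $m\ge1$ and $i\in\{1,2,3\}$. Put
$$
P=V\ast\Big(\mathop{\ast}_{\gamma\in F}B_\gamma\Big),
$$
where each $B_\gamma$ is a copy of $B$. The group $F$ acts on $P$ by automorphisms $u\mapsto\gamma(u)$: it acts on $V$ through $\cT$ and permutes the copies of $B$. We identify $B$ with $B_1$, so that $B_\gamma=\gamma(B)$.

The normal subgroups of the countable group $P$ form a closed $F$-invariant subset $\cN$ of $2^P$. Let $R_0(S)\in\cN$ be the normal closure of the leaves deleted from $\cT$ to get $\cT_S$. The map $R_0\colon2^F\to\cN$ is Borel and $F$-equivariant, and
\begin{equation}\label{G0}
P/R_0(S)=V_S\ast\Big(\mathop{\ast}_{\gamma\in F}B_\gamma\Big).
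\end{equation}

\begin{prop}\label{family}
There are $F$-equivariant Borel maps $R_1,R_\infty\colon2^F\to\cN$ such that, for every $S\subseteq F$, we have $R_0(S)\le R_1(S)\le R_\infty(S)$ and
\begin{enumerate}
\item[(a)] the maps from $P/R_0(S)$ to $P/R_1(S)$ and to $P/R_\infty(S)$ are torsion-faithful;
\item[(b)] each $Q_k\le P$ maps onto $P/R_1(S)$;
\item[(c)] $P/R_1(S)$ is acylindrically hyperbolic, and $P/R_\infty(S)$ is infinite and simple.
\end{enumerate}
\end{prop}

The proof is an induction, and we begin by fixing the data for all its steps. Let $a_k,b_k\in Q_k$ and the generating set $A_k$ of $Q_k$ be given by Lemma \ref{uniform}. Let $g_1,g_2,\dots$ be an enumeration of $P$. Define families of infinite cyclic subgroups of $P$ by
\begin{align*}
\cC_0&=\{\langle\gamma(a_k)\rangle,\ \langle\gamma(b_k)\rangle\mid\gamma\in F,\ k\in\N\},\\
\cC_m&=\{\langle\gamma(c_{m,i})\rangle\mid\gamma\in F,\ i=1,2,3\}\qquad(m\ge1).
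\end{align*}
Let $X_0$ be the union of the whole group $V$, all the sets $\gamma(A_k)$, and all the elements $\gamma(c_{m,i})^{\pm1}$. Put
$$
X_{m+1}=X_m\cup\bigcup_{H\in\cC_m}H\ \cup\ \{\gamma(g_{m+1})^{\pm1}\mid\gamma\in F\}.
$$
Each $X_m$ is an $F$-invariant generating set of $P$. Fix an enumeration $X_m=\{x_{m,0},x_{m,1},\dots\}$.

Let $\cN_m$ be the set of all $R\in\cN$ such that the members of $\bigcup_{m'\ge m}\cC_{m'}$ map injectively to $P/R$, and their images form a hyperbolically embedded family with respect to the image of $X_m$. This set is $F$-invariant. It is Borel, because word lengths, the metrics $\hd$, the four-point inequality and finiteness of balls can all be expressed by quantifying over countable sets.

\begin{lem}\label{step}
For each $m\ge0$ there is an $F$-equivariant Borel map $\Phi_m\colon\cN_m\to\cN_{m+1}$ such that, for all $R\in\cN_m$, we have $R\le\Phi_m(R)$ and
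\begin{enumerate}
\item[(a)] the map $P/R\to P/\Phi_m(R)$ is torsion-faithful;
\item[(b)] if $m=0$, then each $Q_k$ maps onto $P/\Phi_m(R)$;
\item[(c)] if $m\ge1$ and $g_m\notin R$, then the image of $g_m$ normally generates $P/\Phi_m(R)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $R\in\cN_m$ and $n\ge1$. We work in $G=P/R$, keeping the same names for the images of elements of $P$. In the notation of Section 3, let $X$ be the image of $X_m$, let $\Hl$ be the image of $\cC_m$, and let $\Kj$ be the image of $\bigcup_{m'>m}\cC_{m'}$.

Our relators are grouped by \emph{sites}. Each site has a position $\gamma\in F$ and two elements $a,b$ generating members of $\cC_m$.
\begin{itemize}
\item If $m=0$, there is one site for each $(\gamma,k)\in F\times\N$, with $a=\gamma(a_k)$ and $b=\gamma(b_k)$.
\item If $m\ge1$, there is one site for each $\gamma\in F$ such that $g=\gamma(g_m)$ is non-trivial in $G$. By Lemma \ref{basic}(a), $g$ lies in at most one of the three subgroups $\langle\gamma(c_{m,i})\rangle$ of $G$. Let $a,b$ be the elements $\gamma(c_{m,i})$ for the two smallest values of $i$ such that $g\notin\langle\gamma(c_{m,i})\rangle$. Note that $g\in X$.
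\end{itemize}
Different sites use different members of $\cC_m$. At a given site, let $M$ be the least positive integer such that $\hd(1,a^r)>n$ and $\hd(1,b^r)>n$ whenever $|r|\ge M$. For $i\ge1$, put
$$
U_i\equiv
\begin{cases}
a^{iM}\,b^{iM} & \text{if } m=0,\\[2pt]
a^{q}\,g\,a^{2q}\,g\,a^{-3q}\;b^{q}\,g\,b^{2q}\,g\,b^{-3q},\quad q=4^iM, & \text{if } m\ge1.
\end{cases}
$$
Here each power of $a$ or $b$ is a single letter of $\cH$, and $g$ is a letter of $X$. The relators of the site are
\begin{equation}\label{rel}
\gamma(x_{m,j})\,U_{jn+1}U_{jn+2}\cdots U_{jn+n},\qquad j=0,1,2,\dots
\end{equation}
Let $\cW(R,n)$ be the set of relators of all sites, and let $R[n]\in\cN$ be the preimage in $P$ of its normal closure in $G$.

The set $\cW(R,n)$ is $n$-sparse. Its words have length $2n+1$ or $10n+1$, which gives (S1). The exponents of $a$ at a site are non-zero multiples of $M$ with pairwise distinct absolute values, and the same holds for $b$. This gives (W2) and (S4). Conditions (W1) and (W3) hold for all powers of (\ref{rel}), because $g\notin\langle a\rangle\cup\langle b\rangle$ and the first letter lies cyclically between a power of $b$ and a power of $a$. Finally, (S3) holds since each $U_i$ has at most six $\cH$-letters, and its last power of $a$ is adjacent to its first power of $b$.

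Call $n$ \emph{good} for $R$ if $R[n]\in\cN_{m+1}$ and the map $P/R\to P/R[n]$ is torsion-faithful. The elements $\gamma(g_{m+1})$, $\gamma\in F$, all have the same $X_0$-length. So Proposition \ref{SCQ} and Lemma \ref{basic}(c) show that every large $n$ is good. Define $\Phi_m(R)=R[n]$, where $n$ is the least integer that is good for $R$.

For fixed $n$, the sites, the elements $a,b$, the integers $M$, the subgroup $R[n]$ and the goodness of $n$ are all defined from $R$ by quantifying over countable sets. Hence $\Phi_m$ is Borel.

Let $\beta\in F$. The isomorphism $P/R\to P/\beta(R)$ induced by $\beta$ respects the images of $X_m$ and of each $\cC_{m'}$, so it preserves the metrics $\hd$. It takes each site at position $\gamma$ to the corresponding site at position $\beta\gamma$, matching the elements $a,b$, the integer $M$ and the words (\ref{rel}). Thus $\beta(R[n])=\beta(R)[n]$ for every $n$, and the same integers are good for $R$ and for $\beta(R)$. Hence $\Phi_m$ is equivariant.

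Part (a) holds by construction. If $m=0$, the relators of the site $(1,k)$ express every element of $X_0$ as a word in $a_k$ and $b_k$, which proves (b). If $m\ge1$ and $g_m\notin R$, there is a site at position $1$. Each of its words $U_i$ becomes trivial when $g=g_m$ is killed. So the relators (\ref{rel}) put every element of $X_m$ in the normal closure of $g_m$, which proves (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{family}]
The group (\ref{G0}) is the free product of $V_S$, copies of the groups $Q_k$, and infinite cyclic groups. On $V_S$ we take the empty family of subgroups and the generating set $V_S$. On a cyclic factor $\langle c\rangle$ we take $\{\langle c\rangle\}\h(\langle c\rangle,\{c^{\pm1}\})$. In both cases any two vertices of the Cayley graph are adjacent. On the copies of $Q_k$ we use Lemma \ref{uniform}. All hyperbolicity constants are thus uniformly bounded, and $R_0(S)\in\cN_0$ by Lemma \ref{free}.

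Put $R_{m+1}(S)=\Phi_m(R_m(S))$ and $R_\infty(S)=\bigcup_m R_m(S)$. These maps are Borel and equivariant. Parts (a) and (b) follow from the corresponding parts of Lemma \ref{step}.

The images of the vertices of $\cT_S$ are pairwise non-conjugate in (\ref{G0}), as one sees in the abelianization. By (a), both $P/R_1(S)$ and $P/R_\infty(S)$ have infinitely many conjugacy classes of torsion elements. In particular, they are infinite and not cyclic. Since $R_1(S)\in\cN_1$, Lemma \ref{basic}(b) shows that $P/R_1(S)$ is acylindrically hyperbolic. A non-trivial element of $P/R_\infty(S)$ is the image of some $g_m\notin R_m(S)$, so it normally generates the group by Lemma \ref{step}(c).
\end{proof}

\section{Proofs of the main results}

It remains to recover the orbit of $S$ from the groups of Proposition \ref{family}. For a group $G$, define a colored graph $\cD(G)$ as follows. Its vertices of color $p_i$ are the conjugacy classes of subgroups of order $p_i$, for $0\le i\le6$. Two vertices of distinct colors $p,p'$ are adjacent if some cyclic subgroup of order $pp'$ contains representatives of both. An embedding of groups induces a color-preserving homomorphism of these graphs. A torsion-faithful epimorphism induces an isomorphism, since it preserves orders and commutes with taking powers.

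\begin{lem}\label{graph}
Let $G$ be $P/R_1(S)$ or $P/R_\infty(S)$. Then $\cD(G)$ is the disjoint union of $\cT_S$ and copies of the graphs $\cD(Q_k)$.
\end{lem}

\begin{proof}
By Proposition \ref{family}(a), we may replace $G$ with the free product (\ref{G0}). The graph of a free product is the disjoint union of the graphs of its factors, so we only need to show that $\cD(V_S)=\cT_S$. To each edge $\{v,v'\}$ of $\cT_S$ corresponds the finite subgroup $\langle v\rangle\times\langle v'\rangle$, and $V_S$ is the tree product of these subgroups, amalgamated over the groups $\langle v\rangle$. Hence every finite subgroup of $V_S$ is conjugate into one of them. Adjacent vertices have distinct colors, so the only subgroups of prime order in $\langle v\rangle\times\langle v'\rangle$ are the two factors. Distinct vertices generate non-conjugate subgroups, as they have distinct images in the abelianization.
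\end{proof}

\begin{lem}\label{rigid}
If there is a color-preserving graph homomorphism $f\colon\cT_S\to\cT_{S'}$, then $S'=\beta S$ for some $\beta\in F$.
\end{lem}

\begin{proof}
The map $f$ sends $F$, the set of vertices of color $p_0$, to itself. There is exactly one path from $\gamma\in F$ with successive colors $p_0,p_1,p_2,p_0$, and it ends at $\gamma s$. Hence $f(\gamma s)=f(\gamma)s$, and likewise $f(\gamma t)=f(\gamma)t$. Thus $f(\gamma)=\beta\gamma$ for all $\gamma\in F$, where $\beta=f(1)$. Considering the leaves of colors $p_5$ and $p_6$, we get $\beta S\subseteq S'$ and $\beta(F\setminus S)\subseteq F\setminus S'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may add $F_2$ to the family and assume that $Q_0=F_2$. We may also replace each $Q_k$ with its quotient by the finite radical. Neither operation affects the hypothesis of (c). If that hypothesis holds, take $p_0=p$.

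Let $R$ be $R_\infty$ for the statement about simple groups, and $R_1$ for the statement about acylindrically hyperbolic groups. Put $G(S)=P/R(S)$. By Proposition \ref{family}, $G(S)$ belongs to the required class and is a quotient of every $Q_k$. In particular, it is represented by the point $R(S)\cap Q_0$ of $\cG_2$, which is a Borel function of $S$. By equivariance, each $\beta\in F$ induces an isomorphism $G(S)\to G(\beta S)$.

Let $\mathcal B$ be the set of all $S$ such that $\cT_S$ is isomorphic to a connected component of some $\cD(Q_k)$. There are countably many such components, so $\mathcal B$ is countable by Lemma \ref{rigid}. Suppose that $S\notin\mathcal B$ and $G(S)\cong G(S')$. By Lemma \ref{graph}, $\cT_S$ is isomorphic to a component of $\cD(G(S'))$, and this component can only be $\cT_{S'}$. So $S$ and $S'$ lie in the same $F$-orbit.

Now assume the hypothesis of (c), and suppose that $G(S)$ embeds in $G(S')$. We obtain a color-preserving homomorphism $\cT_S\to\cD(G(S'))$. The tree $\cT_S$ is connected and has vertices of color $p_0$, while the graphs $\cD(Q_k)$ have none. So the image lies in $\cT_{S'}$, and again $S$ and $S'$ lie in the same orbit by Lemma \ref{rigid}.

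The orbit equivalence relation $E_\infty$ of the action of $F$ on $2^F$ is universal \cite[Proposition 1.8]{DJK}. Let $f\colon Z\times\mathbb R\to2^F$ be a reduction to $E_\infty$ of the product of $E$ with the equality relation on $\mathbb R$. The sets $f(Z\times\{r\})$, $r\in\mathbb R$, are pairwise disjoint, so one of them misses $\mathcal B$. For this $r$, the groups $G_z=G(f(z,r))$ have all the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Simple groups form a Borel subset of $\cG$, and Kazhdan groups form an open subset \cite{Sha}. So the relations in question are countable Borel equivalence relations. Apply Theorem \ref{main} with every $Q_k$ equal to a torsion-free cocompact lattice in $Sp(2,1)$. Such a lattice is non-elementary hyperbolic and has property (T), which passes to quotients. By (b) and (c), the map $z\mapsto G_z$ reduces $E$ both to isomorphism and to bi-embeddability.
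\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Apply Theorem \ref{main} to the family consisting of all non-elementary hyperbolic groups and of the acylindrically hyperbolic Kazhdan group of non-uniform exponential growth from \cite[Theorem 2]{SS}. Part (a) is immediate, and it implies (b) by \cite[Lemma 5.2]{MO}. Each $G_z$ is an infinite Kazhdan group, so it is non-amenable and has exponential growth. The infimum of the growth rates does not increase under epimorphisms, which gives (c).
\end{proof}

\begin{rem}
The groups $G_z$ are distinguished by their torsion, so the argument says nothing about isomorphism of torsion-free simple groups.
\end{rem}

\end{document}
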